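\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\CIc}{C^\infty_{\mathrm c}}
\newcommand{\eps}{\varepsilon}

\title[Uncertainty and quantum limits in higher rank]{An uncertainty principle for quantum limits in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantum unique ergodicity on compact quotients of $\SL_n(\R)/\SO(n)$ up to an error which tends to zero with the rank: every regular quantum limit has a Haar component, of weight $1-\OO(\sqrt{\log n/n})$. For division algebras of prime degree, and for irreducible quotients of products of hyperbolic planes, the error is exponentially small in the rank. No Hecke operators are used. The proof combines measure rigidity with an uncertainty principle applied to many Ehrenfest times at once.
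\end{abstract}

\maketitle
\addtocounter{section}{1}

This paper uses an \emph{uncertainty principle} to show that eigenfunctions on certain locally symmetric spaces of large rank are \emph{almost equidistributed}. The link between the two is the exact equivariance of the principal series.

On a hyperbolic surface, the fractal uncertainty principle of Bourgain--Dyatlov~\cite{BD} prevents a wave of frequency $1/h$ from staying near a fractal set of geodesics for times of order $\log(1/h)$. This gives an essential spectral gap for convex co-compact surfaces~\cite{DZa,BD} and full support of quantum limits on compact ones~\cite{DJ}. Dyatlov--Zworski~\cite{DZw} found that the first application needs no long time microlocal calculus, because the group action does the propagation. We take that point of view to higher rank. There time is a vector, and one can find many times any two of which are an Ehrenfest time apart.

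Let $G=\SL_n(\R)$, $n\geq3$, or $G=\SL_2(\R)^r$, $r\geq 2$. Let $K$ be the subgroup of orthogonal matrices and $A=\exp\mathfrak a$ the subgroup of positive diagonal matrices. For a lattice $\Gamma\subset G$ put
$$
\X:=\Gamma\backslash G,\qquad M:=\X/K,
$$
and denote by $m$ the Haar probability measure on $\X$, as well as its projection to $M$. Let $u_j\in L^2(M)$ be normalized joint eigenfunctions of the invariant differential operators, with spectral parameters $\nu_j\in\mathfrak a^*\simeq\mathfrak a$. We call the sequence \emph{regular} if
\begin{equation}\label{e:regular}
h=h_j:=|\nu_j|^{-1}\to0,\qquad h\nu_j\to\xi_0,\qquad \alpha(\xi_0)\neq0\ \text{ for every root }\alpha .
\end{equation}
This is the nondegeneracy condition of Silberman--Venkatesh~\cite{SV1}. Along a subsequence, the measures $|u_j|^2m$ converge to the projection of an $A$-invariant measure $\mu$ on $\X$, the limit of their microlocal lifts. It is due to Lindenstrauss~\cite{L1} and~\cite{SV1}, and we construct it in~\S\ref{s:lift}. We call $\mu$ a \emph{regular quantum limit}. Since $m$ is ergodic,
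$$
\mu=c\,m+\mu_{\rm sing},\qquad c\geq0,\quad \mu_{\rm sing}\perp m.
$$
The quantum unique ergodicity conjecture of Rudnick--Sarnak~\cite{RS}, in the higher rank form of~\cite{SV1}, predicts that $\mu_{\rm sing}=0$. We prove this up to a small error.

\begin{theo}
Let $\mu$ be a regular quantum limit and put $w:=\mu_{\rm sing}(\X)$.
\begin{enumerate}
\item If $\Gamma$ is any lattice in $\SL_n(\R)$, $n\geq3$, then, with an absolute constant $C$,
$$
w\leq\min\Big(1-2^{1-n},\ C\sqrt{\tfrac{\log n}{n}}\,\Big).
$$
\item If $n\geq 3$ is prime and $\Gamma\subset\SL_n(\R)$ is the group of norm one elements of an order in a central simple $\mathbb Q$-algebra of degree $n$, then $w\leq\binom n{\lfloor n/2\rfloor}^{-1}$.
\item If $\Gamma$ is an irreducible lattice in $\SL_2(\R)^r$, $r\geq2$, then $w\leq2^{-r}$.
\end{enumerate}
In particular, if $M$ is compact then $\mu\geq(1-w)m$, and for every open $\Omega\subset M$
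\begin{equation}\label{e:mass}
\liminf_{j\to\infty}\int_\Omega|u_j|^2\,dm\ \geq\ (1-w)\,m(\Omega).
\end{equation}
\end{theo}

\noindent\textbf{Remark.} The closest earlier work is that of Anantharaman--Silberman~\cite{AS}, who combined entropy bounds in the style of~\cite{An,AN} with measure rigidity. On compact quotients they obtained a Haar component when $n=3$, of weight at least $\frac14$. They also obtained one for lattices coming from division algebras, where their bound is $\frac12$ in prime degree and smaller otherwise. For general compact quotients with $n\geq4$, as far as we know, even the full support of $\mu$ was open.

For eigenfunctions of the Hecke operators, the conjecture was proved by Lindenstrauss~\cite{L2} on compact congruence surfaces and by Silberman--Venkatesh~\cite{SV2} for division algebras of prime degree. Brooks--Lindenstrauss~\cite{BL} treat irreducible quotients of $\mathbb H^2\times\mathbb H^2$ when one of the two frequencies stays bounded. For recent work on uncertainty principles and quantum limits in rank one, see~\cite{Co,KM,CD}. We do not prove the full conjecture $w=0$ for any fixed $M$. Nor do we treat singular directions $\xi_0$, or escape of mass when $M$ is not compact.

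\medskip\noindent\textbf{Outline of the proof.}
The mechanism is visible for $G=\SL_2(\R)$, with roots $\pm\alpha$, when $\mu$ gives mass $w$ to a closed geodesic. The eigenfunction gives an equivariant isometry $\iota$ from a principal series $L^2(\R)$ to $L^2(\X)$. Let $v$ be a bump function of small width $\delta$ and put $\phi:=\iota v$. Choose $p\in\X$ at random with density $|\phi|^2$, and let $p'$ be its image under the geodesic flow at time $\log(\delta^2/h)$. Both $p$ and $p'$ have laws close to $\mu$.

The rescaled horocyclic derivatives $D_+=-i\delta X_\alpha$ and $D_-=-i(h/\delta)X_{-\alpha}$ act on $\phi$ like momentum and position. In the limit, $p$ is a $\mu$-random point displaced along its stable horocycle by an amount proportional to the value of $D_-$. If that point lies on the closed geodesic, the displacement can be read off from $p$. On this event $D_-\phi=a\phi$ with a \emph{real} function $a$. In the same way $D_+\phi=b\phi$, with $b$ real, on the event that $p'$ comes from the closed geodesic. Where both events occur, $D_-\phi\,\overline{D_+\phi}$ is real, which contradicts the commutation relation. So the events are disjoint and $2w\leq1$. The idea that scars an Ehrenfest time apart exclude each other goes back to the work of Faure--Nonnenmacher~\cite{FN} on cat maps.

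For $\SL_2(\R)^r$ we use the $2^r$ vertices of a cube of times. By measure rigidity $\mu_{\rm sing}$ has zero entropy, which is all that the argument above needs. Hence at most one vertex is singular, and $2^rw\leq1$. For a general lattice in $\SL_n(\R)$, a singular component may have zero entropy along some roots only. We therefore prove the exclusion one root at a time (Proposition~\ref{p:main}) and finish with a combinatorial argument.

\medskip\noindent\textbf{Notation:}
We drop the index $j$ and pass to subsequences freely. The letter $C$ denotes constants independent of $h$ and $\delta$. We write $\Op$ for the semiclassical Weyl quantization on $\R^d$, and use only its basic properties and those of defect measures~\cite[Chapters~4,~5]{Zw}. Put $[n]:=\{1,\dots,n\}$.

\section{Ingredients}

\subsection{Principal series}\label{s:ps}

We realize $\SL_2(\R)^r$ by block diagonal matrices and identify $\mathfrak g^*$ with $\mathfrak g$ using $\langle Y,Y'\rangle=\tr YY'$. Let $\Sigma$ be the set of roots. For $\alpha\in\Sigma$, let $X_\alpha$ be the corresponding elementary matrix and $H_\alpha:=[X_\alpha,X_{-\alpha}]$. For a matrix $Y$, let $Y_\alpha:=\langle Y,X_{-\alpha}\rangle$ be its entry in the position of $X_\alpha$. Let $N,\overline N$ be the upper and lower unipotent subgroups, $\rho$ the half sum of the positive roots, and $\widetilde A$ the group of all diagonal matrices in $G$.

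The spherical principal series $\pi=\pi_\nu$ acts by left translations on functions $v$ on $G$ satisfying
$$
v(g a\bar n)=e^{\langle\rho-i\nu,\log|a|\rangle}v(g),\qquad a\in\widetilde A,\quad \bar n\in\overline N.
$$
Restricting to $N=\{e^x\mid x=\sum_{\gamma>0}x_\gamma X_\gamma\}$, we realize it unitarily on $L^2(\R^d)$, $d=\dim N$. Schwartz functions are smooth vectors. The representation is irreducible, so an eigenfunction $u$ with parameter $\nu$ determines a $G$-equivariant isometry
$$
\iota:L^2(\R^d)\to L^2(\X)
$$
taking the $K$-invariant unit vector to $u$. Here $G$ acts on $\X$ on the right.

From the definition, for $s\in\mathfrak a$ and $\beta\in\Sigma$,
\begin{align}
\label{e:dilation}
\pi(e^s)v(x)&=e^{\langle i\nu-\rho,s\rangle}\,v\big((e^{-\gamma(s)}x_\gamma)_{\gamma>0}\big),\\
\label{e:generator}
\pi(X_\beta)&=\sum_{\gamma>0}P_{\beta\gamma}(x)\,\partial_{x_\gamma}+\langle i\nu-\rho,Q_\beta(x)\rangle .
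\end{align}
The polynomials $P_{\beta\gamma}$ and $Q_\beta$ do not depend on $\nu$. Give $x_\gamma$ the weight $\gamma$. Conjugating by~\eqref{e:dilation}, we see that $P_{\beta\gamma}$ is homogeneous of weight $\gamma-\beta$ and $Q_\beta$ is homogeneous of weight $-\beta$.

The principal symbol of $\frac hi\pi(Y)$, $Y\in\mathfrak g$, converges to $\langle\Xi(x,\eta),Y\rangle$. Here $\Xi(x,\eta)=\Ad(e^x)(\xi_0+\zeta)$, and $\eta\mapsto\zeta\in\overline{\mathfrak n}$ is a linear isomorphism for each $x$. By~\eqref{e:regular}, $\Xi$ is a diffeomorphism from $T^*\R^d$ onto the open subset $\Ad(N\overline N)\xi_0$ of the orbit $\Ad(G)\xi_0\simeq G/\widetilde A$. We use it to identify the two sets. The origin corresponds to $\xi_0$, and for $\gamma>0$
\begin{equation}\label{e:linear}
\langle\Xi,X_\gamma\rangle=-\eta_\gamma+\OO(|x|^2+|\eta|^2),\qquad
\langle\Xi,X_{-\gamma}\rangle=-\gamma(\xi_0)x_\gamma+\OO(|x|^2+|\eta|^2).
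\end{equation}

\subsection{The microlocal lift}\label{s:lift}

For $f\in\CIc(\X)$ put $T(f):=\iota^*f\iota$. Equivariance gives
\begin{equation}\label{e:T}
\|T(f)\|\leq\sup|f|,\qquad[\pi(Y),T(f)]=T(Yf).
\end{equation}
The next lemma, a first order version of Beals's theorem, shows that such an operator has a symbol. Its proof is in the Appendix. Let $e_z$ be the Gaussian coherent state at $z\in\R^{2d}$, and let $\Op^+(\sigma):=(2\pi h)^{-d}\int\sigma(z)\langle\,\cdot\,,e_z\rangle e_z\,dz$ be the anti-Wick quantization.

\begin{lemm}\label{l:beals}
Let $\chi\in\CIc(\R^{2d};[0,1])$. Let $P_1,\dots,P_l$ be first order semiclassical differential operators whose coefficients are polynomials of bounded degree, convergent as $h\to0$. Assume that their principal symbols are real, and that the limits of these form an injective immersion near $\supp\chi$. Suppose that $\|B\|\leq C_0$ and
$$
\|\Op(c)[B,P_a]\Op(c')\|\leq C_0h\|c\|_{C^k}\|c'\|_{C^k}
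$$
for some $k$, all $a$, and all smooth $c,c'$ supported in $\supp\chi$. Then for small $h$ there is a $C$-Lipschitz function $\sigma_h$, $|\sigma_h|\leq C$, such that
$$
\|\Op(\chi)B\Op(\chi)-\Op^+(\sigma_h)\|\leq C\sqrt h .
$$
The constant $C$ depends on $B$ only through $C_0$ and $k$.
\end{lemm}

Call a bounded sequence $v\in L^2(\R^d)$ \emph{tight} if $\limsup\|v-\Op(\chi)v\|$ can be made arbitrarily small by a choice of $\chi\in\CIc$. Two sequences $v,v'$ have \emph{joint defect measure} $\lambda$ if $\langle\Op(c)v,v'\rangle\to\int c\,d\lambda$ for all $c\in\CIc$. The following description of the lift is in the spirit of Nelson--Venkatesh~\cite{NV}.

\begin{lemm}\label{l:lift}
Along a subsequence, there is an $\widetilde A$-invariant measure $\mu$ on $\X$ of mass at most~$1$ with the following property. If $v,v'$ are tight and have joint defect measure $\lambda$, then
\begin{equation}\label{e:lift}
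\int_\X f\,\iota v\,\overline{\iota v'}\,dm\ \to\ \iint f(zg^{-1})\,d\mu(z)\,d\lambda\big(\Ad(g)\xi_0\big),\qquad f\in C_{\rm c}(\X).
\end{equation}
Moreover, $|u|^2m$ converges vaguely to the projection of $\mu$ to $M$.
\end{lemm}

\begin{proof}
By~\eqref{e:T}, Lemma~\ref{l:beals} applies to $T(f)$ and the operators $\frac hi\pi(Y)$. Take a countable dense set of $f$'s and a sequence of $\chi$'s equal to $1$ on growing balls. The Arzel\`a--Ascoli theorem gives a subsequence and bounded continuous functions $\sigma_f$ such that
$$
\langle T(f)v,v'\rangle\to\int\sigma_f\,d\lambda\quad\text{for all tight }v,v'.
$$
The functional $f\mapsto\sigma_f(\xi_0)$ is positive and has norm at most $1$. It defines $\mu$.

Let $v$ be a normalized bump function of width $\sqrt h$ at the origin, and let $g\in N\overline N\widetilde A$. Near the origin, $\pi(g)$ acts by a diffeomorphism and a smooth oscillating factor. Hence $\pi(g)v$ is tight and its defect measure is a point mass. The point is $\Ad(g)\xi_0$, because $\pi(Y)\pi(g)=\pi(g)\pi(\Ad(g^{-1})Y)$. As $\iota\pi(g)v=(\iota v)(\,\cdot\,g)$, we get
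$$
\sigma_f(\Ad(g)\xi_0)=\int f(zg^{-1})\,d\mu(z).
$$
This proves~\eqref{e:lift} and, for $g\in\widetilde A$, the invariance of $\mu$.

The $K$-invariant vector is a fixed $L^2$ function times $e^{-i\langle\nu,\psi(x)\rangle}$, with a fixed smooth $\psi$, so it is tight. It is annihilated by $\pi(Y)$ for antisymmetric $Y$. Its defect measure is therefore supported on the symmetric matrices in the orbit, that is, on $\Ad(K)\xi_0$. The last claim follows from~\eqref{e:lift} with $K$-invariant $f$.
\end{proof}

The lifts in~\cite{L1,SV1} are limits of $|\iota v|^2m$ for particular vectors $v$ which concentrate at $\xi_0$. Up to the choice of a Weyl chamber, they thus agree with $\mu$.

\subsection{Types of invariant measures}\label{s:types}

Let $\mu$ be any finite $A$-invariant measure on $\X$. The \emph{type} $\Psi(z)\subset\Sigma$ of a point $z$ is the set of roots $\alpha$ for which the leafwise measure of $\mu$ at $z$ along $\exp(\R X_\alpha)$ is not a point mass. We refer to~\cite{EL} for leafwise measures. The type is $A$-invariant, and it is empty exactly on the ergodic components on which all elements of $A$ have zero entropy. We use the following known results.

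\begin{prop}\label{p:rigidity}
There is a set $Z\subset\X$ of full measure, on which the level sets of $\Psi$ are $\sigma$-compact, with the following properties.
\begin{enumerate}
\item[(a)] Let $g$ lie in a maximal unipotent subgroup normalized by $A$. If $z,zg\in Z$, then $\Psi(zg)=\Psi(z)$ and $g$ lies in the group generated by $\exp(\R X_\alpha)$, $\alpha\in\Psi(z)$.
\item[(b)] For $z\in Z$ we have $\Psi(z)=-\Psi(z)$. If $G=\SL_n(\R)$, there is a partition of $[n]$ such that $\Psi(z)$ consists of the roots $s_i-s_j$ with $i,j$ in the same block.
\item[(c)] If $G=\SL_n(\R)$, $n\geq3$, then the restriction of $\mu$ to $\{\Psi=\Sigma\}$ is a multiple of $m$.
\item[(d)] In cases (2) and (3) of the Theorem, the restriction of $\mu$ to $\{\Psi\neq\emptyset\}$ is a multiple of~$m$.
\end{enumerate}
\end{prop}

Part (a) is the Hopf argument together with the product structure of leafwise measures. Parts (b) and (c) come from the symmetry of entropy and the high entropy theorem of Einsiedler--Katok. All three hold for any lattice, see~\cite{EK}, \cite[\S\S2--3]{EKL} and~\cite[\S\S7--9]{EL}. Part (d) is the classification of measures of positive entropy. In case~(2) it is due to Einsiedler--Katok--Lindenstrauss~\cite{EKL}, and it is used for division algebras in~\cite{AS,SV2}. In case~(3) it is due to Lindenstrauss~\cite[Theorem~1.1]{L2}.

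By (a) and (b), for $g$ as in (a),
\begin{equation}\label{e:entry}
z,zg\in Z,\quad\alpha\notin\Psi(z)\quad\Longrightarrow\quad g_\alpha=0.
\end{equation}
The \emph{type law} of a quantum limit $\mu$ is the probability distribution which gives each $\Psi^*\neq\Sigma$ the mass $\mu\{\Psi=\Psi^*\}$, and gives the remaining mass to $\Sigma$.

\subsection{Configurations of times}\label{s:config}

A \emph{configuration} is a finite set $S\subset\mathfrak a$ such that
$$
\max_S\alpha-\min_S\alpha=1\quad\text{for every }\alpha\in\Sigma .
$$
Its elements are times, measured in units of $\log(1/h)$. For $\SL_n(\R)$ we identify $\mathfrak a$ with $\R^n$ modulo constants, and write $\one_I$ for the indicator vector of $I\subset[n]$. We need three examples:
\begin{itemize}
\item for $\SL_2(\R)^r$, the $2^r$ points at which every positive root equals $0$ or $1$;
\item for $\SL_n(\R)$, the \emph{cube} $\{\frac12\one_I\mid I\subset[n]\}$;
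\item for $\SL_n(\R)$ and an ordering of $[n]$, the \emph{simplex} $\{\one_{I_a}\mid a\in\mathbb Z/n\}$, where $I_a$ consists of the first $a$ elements.
\end{itemize}

\section{Proof of the main theorem}

Fix a regular sequence and its limit $\mu$. The Theorem will follow in~\S\ref{s:end} from this uncertainty principle, which we prove in~\S\S\ref{s:apriori}--\ref{s:pairs}.

\begin{prop}\label{p:main}
Fix a finite family of configurations. For each $S$ in the family there are random types $(\Psi_s)_{s\in S}$, defined on a common probability space, such that:
\begin{enumerate}
\item[(i)] each $\Psi_s$ has the type law of $\mu$;
\item[(ii)] if $\alpha\in\Sigma$ and $\alpha(s'-s)=1$, then $\alpha\in\Psi_s\cup\Psi_{s'}$ almost surely;
\item[(iii)] if every root takes a value in $\{0,\pm1\}$ at $s'-s$, then the joint law of $(\Psi_s,\Psi_{s'})$ depends only on $s'-s$, and not on $S$ or $s$.
\end{enumerate}
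\end{prop}

\subsection{A priori bounds}\label{s:apriori}

Fix a configuration $S$ and $\delta\in(0,1)$. For $h<\delta^2$ put
$$
\tau:=\log(\delta^2/h),\qquad\eps_\beta:=\delta\exp\big(\tau\min_S\beta\big),\quad\beta\in\Sigma .
$$
Then
\begin{equation}\label{e:scales}
\eps_\beta\eps_{-\beta}=h,\qquad\eps_{\beta_1}\cdots\eps_{\beta_k}\leq\eps_\beta\quad\text{if }\beta_1+\dots+\beta_k=\beta\in\Sigma.
\end{equation}
Fix $\theta\in\CIc((-1,1))$ with $\|\theta\|_{L^2}=1$, and define
$$
v(x):=\prod_{\gamma>0}\eps_\gamma^{-1/2}\theta(x_\gamma/\eps_\gamma),\qquad
\phi:=\iota v,\qquad v^s:=\pi(e^{-\tau s})v,\qquad D_\beta:=-i\eps_\beta X_\beta .
$$
The operators $D_\beta$ act on $v$ through $\pi$ and on $\phi$ as vector fields.

For $s\in S$ let $\mathfrak n_s$ be the span of those $X_\beta$ for which $\beta(s)=\min_S\beta$. These roots are closed under addition, and they are positive on $\bar s-s$, where $\bar s$ is the barycenter of $S$. So $N_s:=\exp\mathfrak n_s$ is a subgroup of a maximal unipotent group normalized by $A$. By~\eqref{e:regular}, $g\mapsto\Ad(g)\xi_0$ is a diffeomorphism from $N_s$ onto $\xi_0+\mathfrak n_s$.

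\begin{lemm}\label{l:apriori}
For each $k$ we have $\|D_{\beta_1}\cdots D_{\beta_k}v\|\leq C_k$, and as $h\to0$
\begin{equation}\label{e:ccr}
[D_\alpha,D_{-\alpha}]v=-i\alpha(\xi_0)v+o(1)_{L^2}.
\end{equation}
For $s\in S$ the sequence $v^s$ is tight. Its defect measure $\lambda_s$ is supported on $\xi_0+\mathfrak n_s$ and satisfies
\begin{equation}\label{e:moment}
\int|\Xi-\xi_0|^4\,d\lambda_s(\Xi)\leq C\delta^4 .
\end{equation}
\end{lemm}

\begin{proof}
Write~\eqref{e:generator} in the variables $y_\gamma=x_\gamma/\eps_\gamma$. A monomial $\prod x_{\gamma_i}$ of $P_{\beta\gamma}$ has $\beta+\sum\gamma_i=\gamma$. By~\eqref{e:scales}, it enters $D_\beta$ with the factor $\eps_\beta\eps_\gamma^{-1}\prod\eps_{\gamma_i}\leq1$. A monomial of $Q_\beta$ enters with a factor at most $Ch^{-1}\eps_\beta\eps_{-\beta}=C$. So in the $y$ variables the coefficients of $D_\beta$ are uniformly bounded polynomials, while $v$ becomes a fixed function. This gives the first claim.

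By~\eqref{e:dilation},
\begin{equation}\label{e:H}
\|(\pi(H)-i\langle\nu,H\rangle)v\|\leq C|H|,\qquad H\in\mathfrak a .
\end{equation}
Since $[D_\alpha,D_{-\alpha}]=-hH_\alpha$, this gives~\eqref{e:ccr}.

Up to a phase, $v^s$ is a product of bump functions of widths $\eps_\gamma e^{-\tau\gamma(s)}\in[h/\delta,\delta]$, so it is tight. We have
\begin{equation}\label{e:conj}
\tfrac hi\pi(X_\beta)\,\pi(e^{-\tau s})=\delta\exp\big(\tau(\beta(s)-\max_S\beta)\big)\,\pi(e^{-\tau s})D_\beta .
\end{equation}
Applying this twice to $v$, we see that $\int\langle\Xi,X_\beta\rangle^4\,d\lambda_s$ is at most $C\delta^4$, and that it vanishes unless $\beta(s)=\max_S\beta$. By~\eqref{e:H}, the diagonal part of $\Xi$ equals $\xi_0$ on $\supp\lambda_s$.
\end{proof}

We regard $\lambda_s$ as a probability measure on $N_s$, writing $\Xi=\Ad(g)\xi_0$. Suppose that $\alpha(s)=\min_S\alpha$. Then Lemma~\ref{l:lift} and~\eqref{e:conj} give, for $k,l\in\{0,1\}$ and $f\in C_{\rm c}(\X)$,
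\begin{equation}\label{e:marginal}
\int_\X f(pe^{\tau s})\,D_{-\alpha}^k\phi\,\overline{D_{-\alpha}^l\phi}\,dm(p)\ \to\
\iint f(zg^{-1})\Big(\frac{\Xi_\alpha}\delta\Big)^{k+l}d\mu(z)\,d\lambda_s(g).
\end{equation}

Push $|\phi|^2m$ forward by the map $p\mapsto(pe^{\tau s})_{s\in S}$. Let $\PP_\delta$ be a weak limit of these measures on the compact space $(\X\cup\{\infty\})^S$, with coordinates $p_s$. By~\eqref{e:marginal}, the law of $p_s$ on $\X$ is that of $zg^{-1}$ under $\mu\times\lambda_s$. Put
$$
\Psi_s:=\Psi(z)\ \text{ if }p_s\in zN_s,\ z\in Z;\qquad\Psi_s:=\Sigma\ \text{ if }p_s\notin ZN_s .
$$
By Proposition~\ref{p:rigidity}(a) this is a well defined Borel function of $p_s$. It has the type law of $\mu$.

\subsection{The uncertainty principle}\label{s:up}

\begin{lemm}\label{l:up}
If $s,s'\in S$ and $\alpha(s'-s)=1$, then $\PP_\delta(\alpha\notin\Psi_s\cup\Psi_{s'})\leq C\delta$.
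\end{lemm}

\begin{proof}
The assumption implies that $X_\alpha\in\mathfrak n_s$ and $X_{-\alpha}\in\mathfrak n_{s'}$. Put $Z_\alpha:=\{z\in Z\mid\alpha\notin\Psi(z)\}$. The event in question is $(p_s,p_{s'})\in E$, where
$$
E:=Z_\alpha N_s\times Z_\alpha N_{s'}\subset\X^2.
$$

Consider the three functions $\phi$, $D_\alpha\phi$, $D_{-\alpha}\phi$. The products of one with the conjugate of another, times $m$, form a positive semidefinite $3\times3$ matrix of measures of bounded mass. Push it forward by $p\mapsto(pe^{\tau s},pe^{\tau s'})$ and take a vague limit. Let $\varkappa$ be the trace of the limit. Taking the square root of the density with respect to $\varkappa$, we get
$$
\mathbf e_0,\mathbf e_+,\mathbf e_-\in L^2(\X^2,\varkappa;\mathbb C^3),
$$
of norm at most $C$, which represent the three functions in the following sense. For $F\in C_{\rm c}(\X^2)$ and $F_h(p):=F(pe^{\tau s},pe^{\tau s'})$,
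$$
\langle F_hD_{-\alpha}\phi,D_\alpha\phi\rangle\to\langle F\mathbf e_-,\mathbf e_+\rangle,
$$
and likewise for the other pairs. The probability to be estimated is $\|\one_E\mathbf e_0\|^2$. We compute $\Im\langle\one_E\mathbf e_-,\mathbf e_+\rangle$ in two ways.

\smallskip\noindent
1. Let $V$ be the vector field $X_\alpha$ on the first factor of $\X^2$, and $V'$ the vector field $X_{-\alpha}$ on the second. For real $F\in\CIc(\X^2)$ we have, uniformly,
$$
\eps_\alpha X_\alpha F_h=\delta(VF)_h+o(1),\qquad\eps_{-\alpha}X_{-\alpha}F_h=\delta(V'F)_h+o(1).
$$
Integrate by parts in $\langle F_hD_{-\alpha}\phi,D_\alpha\phi\rangle-\langle F_hD_\alpha\phi,D_{-\alpha}\phi\rangle$ and use~\eqref{e:ccr}. This gives
\begin{equation}\label{e:stokes}
2\Im\langle F\mathbf e_-,\mathbf e_+\rangle+\alpha(\xi_0)\langle F\mathbf e_0,\mathbf e_0\rangle
=\delta\big\langle(V'F)\mathbf e_+-(VF)\mathbf e_-,\mathbf e_0\big\rangle .
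\end{equation}
Fix a real $\psi\in\CIc(\R^2)$ of integral $1$. Apply~\eqref{e:stokes} to
$$
F=\iint\psi(t,t')\,F_0\circ e^{tV+t'V'}\,dt\,dt',
$$
moving the derivatives onto $\psi$. Both sides are then integrals of $F_0$ against finite measures, so the identity extends from $F_0\in\CIc$ to all real bounded Borel $F_0$. The set $E$ is invariant under both flows. Hence $F_0=\one_E$ gives
\begin{equation}\label{e:way1}
2\Im\langle\one_E\mathbf e_-,\mathbf e_+\rangle=-\alpha(\xi_0)\|\one_E\mathbf e_0\|^2 .
\end{equation}

\smallskip\noindent
2. Suppose that $zg^{-1}=z'g'^{-1}$, where $z,z'\in Z_\alpha$ and $g,g'\in N_s$. Put $\Xi=\Ad(g)\xi_0$ and $\Xi'=\Ad(g')\xi_0$. We claim that
\begin{equation}\label{e:quadratic}
|\Xi_\alpha-\Xi'_\alpha|\leq C\big(|\Xi-\xi_0|+|\Xi'-\xi_0|\big)^2 .
\end{equation}
This is trivial unless $g,g'$ are close to the identity. In that case, up to quadratic errors,
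$$
\Xi_\alpha-\Xi_\alpha'=\alpha(\xi_0)(g'_\alpha-g_\alpha)=\alpha(\xi_0)(g^{-1}g')_\alpha,
$$
and the right hand side vanishes by~\eqref{e:entry}.

Let $a(p)$ be the conditional expectation of $\Xi_\alpha/\delta$ given $p=zg^{-1}$, with respect to $\mu\times\lambda_s$. It is real, and its $L^2$ norm is at most $C$. A conditional variance is half the mean square difference of two conditionally independent samples. So~\eqref{e:marginal}, \eqref{e:quadratic} and~\eqref{e:moment} give
$$
\|\one_E(\mathbf e_--a(p_s)\mathbf e_0)\|^2\leq
\iint_{Z_\alpha\times N_s}\Big(\frac{\Xi_\alpha}\delta-a(zg^{-1})\Big)^2d\mu\,d\lambda_s\leq C\delta^2 .
$$
Since $Z_{-\alpha}=Z_\alpha$, the same argument at $s'$ gives a real function $b$ with $\|\one_E(\mathbf e_+-b(p_{s'})\mathbf e_0)\|\leq C\delta$. The number $\langle\one_Ea\mathbf e_0,b\mathbf e_0\rangle$ is real. Therefore
$$
|\Im\langle\one_E\mathbf e_-,\mathbf e_+\rangle|\leq C\delta.
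$$
The lemma follows from this and~\eqref{e:way1}, because $\alpha(\xi_0)\neq0$.
\end{proof}

\subsection{Correlations between two times}\label{s:pairs}

Translating a configuration by $-s$ replaces $v$ by a unimodular multiple of $v^s$, and it leaves $\PP_\delta$ unchanged. For part~(iii) of Proposition~\ref{p:main} it is thus enough to consider pairs $(0,s)$.

\begin{lemm}\label{l:pairs}
Let $S,S'$ be configurations containing $0$ and $s$, where $\beta(s)\in\{0,\pm1\}$ for all $\beta\in\Sigma$. Let $\PP_\delta,\PP'_\delta$ be the corresponding limits, taken along the same subsequence. Then for $f,f'\in\CIc(\X)$,
$$
\Big|\int f(p_0)f'(p_s)\,d\PP_\delta-\int f(p_0)f'(p_s)\,d\PP'_\delta\Big|\leq C_{f,f'}\,\delta .
$$
\end{lemm}

\begin{proof}
Call the variable $x_\gamma$ \emph{active} if $\gamma(s)\neq0$ and \emph{passive} otherwise. For both configurations,
$$
\eps_\gamma=\delta\ \text{ if }\gamma(s)=1,\qquad\eps_\gamma=h/\delta\ \text{ if }\gamma(s)=-1,\qquad
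\eps_\gamma\in[h/\delta,\delta]\ \text{ if }\gamma(s)=0.
$$
So the two test vectors have the form $Jv_0$ and $Jv_0'$. Here $v_0,v_0'$ are functions of the passive variables, and the isometry $J$ is multiplication by a common bump function of the active ones. Put
$$
F(p):=f(p)f'(pe^{\tau s}),\qquad B:=J^*T(F)J.
$$
We have to compare $\langle Bv_0,v_0\rangle$ with $\langle Bv_0',v_0'\rangle$.

Let $\beta(s)=0$. Then $X_\beta$ commutes with $e^{\tau s}$, so $\|[\pi(X_\beta),T(F)]\|\leq C_{f,f'}$ by~\eqref{e:T}. Let $\pi_0(X_\beta)$ be the sum of the terms of~\eqref{e:generator} which involve only passive variables and derivatives. By homogeneity, each remaining term is of one of two kinds.
\begin{itemize}
\item It contains an active derivative $\partial_{x_\gamma}$. Then it also contains a factor $x_{\gamma'}$ with $\gamma'(s)=\gamma(s)$, and $\eps_{\gamma'}=\eps_\gamma$.
\item It contains an active variable but no active derivative. Then it contains a product $x_\gamma x_{\gamma'}$ with $\gamma(s)=1$, $\gamma'(s)=-1$. This product is $\OO(h)$ on the support, which compensates for the passive derivative or the factor $\nu$.
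\end{itemize}
Hence $\|(\pi(X_\beta)J-J\pi_0(X_\beta))\Op(c)\|\leq C\|c\|_{C^k}$ for $c$ supported in the unit ball, uniformly in $h$ and $\delta$.

Together with its adjoint, this shows that $B$ and the operators $\frac hi\pi_0(X_\beta)$ satisfy the commutator bound of Lemma~\ref{l:beals}, with $C_0$ independent of $\delta$. By~\eqref{e:linear}, their symbols are coordinates near the origin of the passive phase space. Apply that lemma with a fixed $\chi$ supported near the origin and equal to $1$ in a neighbourhood of it. The sequences $v_0,v_0'$ are tight, and their defect measures have second moments at most $C\delta^2$. So both $\langle Bv_0,v_0\rangle$ and $\langle Bv'_0,v'_0\rangle$ equal $\sigma_h(0)+\OO(\delta)+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}]
For each $\delta$, use one subsequence for all the configurations. Let $\delta\to0$ along a sequence for which the joint laws of $(\Psi_s)_{s\in S}$ converge. These are finitely many laws on finite sets. The limits satisfy~(i), and Lemma~\ref{l:up} gives~(ii).

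Given a type $\Psi^*\neq\Sigma$ and $\eps>0$, choose $f\in\CIc(\X;[0,1])$ within $\eps$ of $\one_{\{\Psi=\Psi^*\}}$ in $L^1(\mu)$. By~\eqref{e:marginal} and~\eqref{e:moment},
$$
\int|f(p_s)-\one_{\{\Psi_s=\Psi^*\}}|\,d\PP_\delta\leq\eps+C_f\delta.
$$
Apply Lemma~\ref{l:pairs} to two such functions, let $\delta\to0$, and then let $\eps\to0$. This shows that the probability of any pair of types different from $\Sigma$ depends only on $s'-s$. These probabilities and~(i) determine the joint law, so~(iii) holds.
\end{proof}

\subsection{End of the proof}\label{s:end}

We begin with parts (2) and (3) of the Theorem. By Proposition~\ref{p:rigidity}(d), each event $\{\Psi_s=\emptyset\}$ has probability at least $w$. By Proposition~\ref{p:main}(ii), two such events are disjoint if some root equals $1$ at $s'-s$.

In case (3) this holds for any two of the $2^r$ points of the first configuration in~\S\ref{s:config}. Hence $2^rw\leq1$. In case (2), take the points $\frac12\one_I$ of the cube with $|I|=\lfloor n/2\rfloor$. For two different sets $I,J$ of this size, pick $i\in I\setminus J$ and $j\in J\setminus I$. The root $s_i-s_j$ equals $1$ at $\frac12(\one_I-\one_J)$. Hence $\binom n{\lfloor n/2\rfloor}w\leq1$.

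We turn to part (1). Types are now partitions of $[n]$. By Proposition~\ref{p:rigidity}(c), $w$ is at most the probability $w'$, under the type law, that there is more than one block.

\smallskip\noindent
\emph{1. The bound $1-2^{1-n}$.} Write $\Psi_I$ for the type at the point $\frac12\one_I$ of the cube. Let $I\neq\emptyset,[n]$. If $I$ is a union of blocks of $\Psi_I$, then by~(ii) every $i\in I$ and $j\notin I$ lie in the same block of $\Psi_{[n]\setminus I}$. That partition then has only one block. So under the type law, $I$ is a union of blocks with probability at most $1-w'$. Summing over the $2^{n-1}-1$ ways to split $[n]$ in two gives
$$
w'\leq(2^{n-1}-1)(1-w'),\quad\text{that is,}\quad w'\leq1-2^{1-n}.
$$

\smallskip\noindent
\emph{2. There is usually a giant block.} For the second bound in~(1) we may assume that $n$ is large. The following lemma is proved in the Appendix. A tournament is an orientation of the complete graph.

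\begin{lemm}\label{l:tournament}
Let $n$ be large and $q:=4\lceil4\log_2n\rceil+2$. Fix a tournament on $[n]$, and let $I\subset[n]$ be uniformly random. With probability at least $1-1/n$, the graph formed by the arcs directed from $I$ to $[n]\setminus I$ has a connected component with at least $n-2q$ vertices.
\end{lemm}

Write $i\to j$ if $i,j$ lie in the same block of $\Psi_I$ for \emph{every} $I$ with $i\in I$, $j\notin I$. By~(ii), almost surely $i\to j$ or $j\to i$ for each $i\neq j$. So this relation contains a tournament. Choose $I$ uniformly and independently of all the types. Then $\Psi_I$ has the type law, and each component in Lemma~\ref{l:tournament} lies in one of its blocks.

Call a partition \emph{lopsided} if the complement $\mathcal E$ of its largest block satisfies $1\leq|\mathcal E|\leq2q$. Let $w''$ be the probability of this under the type law. We have shown that
\begin{equation}\label{e:giant}
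w'\leq w''+1/n .
\end{equation}

\smallskip\noindent
\emph{3. Lopsided partitions are rare.} Choose a uniformly random ordering of $[n]$, and count positions modulo $n$. Given the ordering, let $(\Psi_a)_{a\in\mathbb Z/n}$ be the types on its simplex. When $\Psi_a$ is lopsided, let $\mathcal E_a$ be the complement of its largest block and let $k_a:=\min\mathcal E_a$, in the usual order of $[n]$.

Put $\ell:=4q+1$, $L:=\lceil\sqrt{\ell n}\,\rceil\leq n/2$, and $\mathcal A:=\{\ell,2\ell,\dots,\lfloor n/\ell\rfloor\ell\}\subset\mathbb Z/n$. For $a\in\mathcal A$ consider the event
$$
R_a:=\{\Psi_a\text{ is lopsided and }k_a\text{ occupies one of the positions }a+1,\dots,a+L\}.
$$
By~(i), $\Psi_a$ is independent of the ordering. Hence $\PP(R_a)=w''L/n$.

Let $a\neq b$ lie in $\mathcal A$, and let $I$ be the set of elements in positions $a+1,\dots,b$. Exchanging $a$ and $b$ if necessary, we have $\ell\leq|I|\leq n/2$. The two times differ by $\one_I$. By~(ii), no pair $i\in I$, $j\notin I$ is separated by both $\Psi_a$ and $\Psi_b$.

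Suppose that both types are lopsided. Then $\mathcal E_a\cap\mathcal E_b=\emptyset$. Indeed, both partitions separate a common element from everything outside $\mathcal E_a\cup\mathcal E_b$, and since $\ell>4q$ there are such points both in $I$ and in its complement. Consequently $k_a\neq k_b$, and both partitions separate these two elements. So either both lie in $I$ or neither does.

On $R_a\cap R_b$ we have $k_b\notin I$, and hence $k_a\notin I$. This forces $|I|<L$, and both elements occupy positions among $b+1,\dots,b+L$. By~(iii), given the set $I$, the pair $(\Psi_a,\Psi_b)$ is independent of the ordering of $[n]\setminus I$. Therefore
$$
\PP(R_a\cap R_b)\leq w''(2L/n)^2\ \text{ if }|I|<L,\qquad\PP(R_a\cap R_b)=0\ \text{ otherwise}.
$$
At most $|\mathcal A|L/\ell$ unordered pairs have $|I|<L$. The Cauchy--Schwarz inequality for $\sum_a\one_{R_a}$ now gives
$$
\Big(|\mathcal A|\frac{w''L}n\Big)^2\leq|\mathcal A|\frac{w''L}n+\frac{2|\mathcal A|L}\ell\cdot\frac{4w''L^2}{n^2}.
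$$
Since $|\mathcal A|\geq n/(2\ell)$, we conclude that
$$
w''\leq\frac{2\ell}L+\frac{16L}n\leq C\sqrt{\frac{\log n}n},
$$
with an absolute constant $C$. Together with~\eqref{e:giant}, this proves part~(1).

Finally, if $M$ is compact then $\mu$ has mass $1$, so $\mu\geq(1-w)m$. The last claim of Lemma~\ref{l:lift} then gives~\eqref{e:mass}.\qed

\section*{Appendix}

It remains to prove the lemma on symbols and the lemma on tournaments.

\begin{proof}[Proof of Lemma~\ref{l:beals}]
Let $p=(p_1,\dots,p_l)$ be the principal symbols. For $y\in\R^l$ and $t\in[0,1]$ put $\chi_t:=\chi e^{ity\cdot p}$. The composition formula and the hypothesis give, for some $k'$,
$$
\begin{aligned}
\partial_t\big(\Op(\chi_{1-t})B\Op(\chi_t)\big)&=i\Op(\chi_{1-t})[B,y\cdot P]\Op(\chi_t)+\OO\big(h(1+|y|)^{k'}\big)\\
&=\OO\big(h(1+|y|)^{k'}\big)
\end{aligned}
$$
in operator norm. Integrate in $t$, and then in $y$ against the Fourier transform of a function $b\in\CIc(\R^l)$. We obtain
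$$
\Op\big((b\circ p)\chi\big)B\Op(\chi)-\Op(\chi)B\Op\big((b\circ p)\chi\big)=\OO(h).
$$
By the assumption on $p$, each coordinate function on $\R^{2d}$ equals $b\circ p$ on $\supp\chi$, with $b$ bounded in $\CIc$ for small $h$. So $B':=\Op(\chi)B\Op(\chi)$ satisfies
$$
\|[B',x_i]\|+\|[B',h\partial_{x_i}]\|\leq Ch.
$$
Let $W_z$ be the Weyl operator which quantizes translation by $z\in\R^{2d}$. It follows that $\|W_zB'W_z^*-B'\|\leq C|z|$. In particular, $\sigma_h(z):=\langle B'e_z,e_z\rangle$ is $C$-Lipschitz.

Passing from $B'$ to $\sigma_h$, and from $\sigma_h$ to $\Op^+(\sigma_h)$, each convolves the Weyl symbol with a Gaussian of variance $h/2$. Thus
$$
\Op^+(\sigma_h)=(2\pi h)^{-d}\int e^{-|z|^2/2h}\,W_zB'W_z^*\,dz=B'+\OO(\sqrt h).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:tournament}]
Put $t:=\lceil4\log_2n\rceil$, so that $q=4t+2$, and write $I^c:=[n]\setminus I$. Any $k$ vertices span $\binom k2$ arcs, so at most $n/2+1$ vertices have out-degree less than $n/4$. By the union bound and Chernoff's inequality, the following hold with probability at least $1-1/n$:
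\begin{itemize}
\item any two vertices with at least $t$ common out-neighbours have one in $I^c$;
\item any two vertices with at least $t$ common in-neighbours have one in $I$;
\item at least $n/10$ vertices of $I$ have at least $n/10$ out-neighbours in $I^c$ each.
\end{itemize}
Assume that they hold. In particular $|I|,|I^c|\geq n/10\geq3q$.

Let $U,U'\subset I$ be disjoint sets of size $q$. We may assume that at least half of the arcs between them go from $U$ to $U'$. Then some $i\in U$ has $2t+1$ out-neighbours in $U'$, and one of these, say $i'$, has $t$ out-neighbours among the others. So $i$ and $i'$ have $t$ common out-neighbours, and they lie in the same component.

It follows that the components cannot be divided into two groups which each contain $q$ points of $I$. Since $|I|\geq3q$, a single component contains all but fewer than $q$ points of $I$. Reversing the arcs gives the same statement for $I^c$. By the third property some arc joins these two large sets, so they lie in one component.
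\end{proof}

\end{document}
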